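\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\U}{\mathcal U}
\newcommand{\Or}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ls}{\mathfrak{ls}}
\newcommand{\gd}{\mathfrak{dg}^{\mathfrak m}}
\newcommand{\godd}{\mathfrak{dg}^{odd}}
\newcommand{\e}{\mathsf e}
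\newcommand{\Ss}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BK}{\mathrm{BK}}

\begin{document}
\title[Free ideals and exceptional elements]{Free ideals in the Lie algebra of zeta and exceptional elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown attached to every even period polynomial an exceptional solution of the linearized double shuffle equations in depth four. He conjectured that these solutions and the zeta elements satisfy only the known quadratic relations. We prove two results towards this conjecture which hold in every depth. First, in the Lie algebra generated by the zeta and exceptional elements, the ideal generated by the exceptional elements is free. Hence a relation with at least two exceptional elements in each term always follows from relations of lower depth. Second, we bound from below the dimension of the space of motivic multiple zeta values of depth $r$ and large weight. The bound has the order of magnitude predicted by Broadhurst and Kreimer. Its leading constant is at least $0.7679^r$, while the predicted constant is of order $(0.7886\ldots)^r$.
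\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a Lie algebra of polynomials which is expected to govern multiple zeta values modulo lower depth. We recall the expected dimensions first, and then the Lie algebra.

\subsection{Dimensions in fixed depth}
The algebra of motivic multiple zeta values $\zeta^{\mathfrak m}(n_1,\ldots,n_r)$ modulo $\zeta^{\mathfrak m}(2)$ is graded by the weight $n_1+\cdots+n_r$ and filtered by the depth $r$. Let $d_{N,r}$ be the dimension of its associated graded in weight $N$ and depth $r$. The motivic form of the Broadhurst--Kreimer conjecture \cite{BK,Br} says that $d_{N,r}=\BK_{N,r}$, where
\begin{equation}\label{BK}
\sum_{N,r}\BK_{N,r}\,s^Nt^r=\frac1{1-\mathbb O(s)t+\mathbb S(s)t^2-\mathbb S(s)t^4},
\end{equation}
with $\mathbb O(s)=s^3/(1-s^2)$ and $\mathbb S(s)=s^{12}/((1-s^4)(1-s^6))$. Both numbers vanish unless $N=2m+r$ for an integer $m$.

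As a function of $s^2$, the series $\mathbb S$ has a double pole at $1$ with leading coefficient $1/6$, and its other poles are simple. Therefore, for fixed $r\geq1$ and $m\to\infty$,
\begin{equation}\label{cr}
\BK_{2m+r,r}\sim c_r\,\frac{m^{r-1}}{(r-1)!},\qquad\text{where}\qquad \sum_{r\ge0}c_ru^r=\frac1{1-u+u^2/6}.
\end{equation}
Explicitly, $c_r=\sqrt3\,(\alpha^{r+1}-(1-\alpha)^{r+1})$ with $\alpha=(3+\sqrt3)/6=0.7886\ldots$

\subsection{Zeta elements and exceptional elements}
We use the notation of Brown \cite{Br}. The number $d_{N,r}$ is the dimension in weight $N$ and depth $r$ of the enveloping algebra $\U\gd$ of the depth-graded motivic Lie algebra. The Lie algebra $\gd$ lies in the Lie algebra $\ls$ of solutions to the linearized double shuffle equations. An element of $\ls$ of weight $N$ and depth $r$ is a polynomial in $y_0,\ldots,y_r$ of degree $N-r$, invariant under translations and cyclic permutations. The \emph{zeta elements} are
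\[
\overline\sigma_{2n+1}=(y_1-y_0)^{2n}\in\gd,\qquad n\ge1 .
\]
They generate a Lie subalgebra $\godd\subset\gd$.

Let $\Ss$ be the space of antisymmetric polynomials $f(X,Y)$ which are even in each variable, are divisible by $XY$, and satisfy
\[
f(X,Y)+f(X-Y,X)+f(-Y,X-Y)=0 .
\]
Such polynomials correspond to cusp forms for $\mathrm{SL}_2(\Z)$, and their coefficients give the quadratic relations between the zeta elements. Put $f_1=f/(XY)$ and $f_0=f_1/(X-Y)$. The \emph{exceptional element} attached to $f$ is
\begin{equation}\label{ef}
\e_f=\cyc\Big(f_1(y_4-y_3,\,y_2-y_1)+(y_0-y_1)\,f_0(y_2-y_3,\,y_4-y_3)\Big),
\end{equation}
where the sum runs over the cyclic permutations of $y_0,\ldots,y_4$. The main theorem of \cite{Br} states that $f\mapsto\e_f$ is an injection of $\Ss$ into $\ls$. We write $\fe\subset\ls$ for the Lie algebra generated by all zeta elements and all exceptional elements.

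\begin{conj}[Brown]
The quadratic relations between zeta elements are the only relations between the generators of $\fe$, and $\fe=\gd=\ls$.
\end{conj}

\subsection{Results}

\subsubsection{The ideal generated by the exceptional elements}
Brown showed that the brackets $\{\e_f,\e_g\}$ satisfy no non-trivial relations. He pointed out that the conjecture might still fail through relations involving several exceptional elements, in weights and depths beyond the reach of computation \cite[\S\S9--10]{Br}. Our first theorem addresses such relations in all weights and depths.

A polynomial in $y_0,\ldots,y_r$ is \emph{sparse} if none of its monomials involves all the variables. For any polynomial $a(y_0,\ldots,y_r)$, define $\pi(a)$ as follows: set $y_0=0$, keep the monomials divisible by $y_1\cdots y_r$, and replace $y_1^{n_1}\cdots y_r^{n_r}$ by the non-commutative word $z_{n_1}\cdots z_{n_r}$.

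\begin{thm}\label{thmA}
The sparse elements of $\fe$ form an ideal $\fs$ which contains every $\e_f$. The map $-\pi$ is an injective homomorphism from $\fs$, with the Ihara bracket, to the free Lie algebra on $z_1,z_2,\ldots$

In particular, $\fs$ is a free Lie algebra, and so is the ideal of $\fe$ generated by the exceptional elements.
\end{thm}

Consider the free Lie algebra on $\bigoplus_n\Q\,\overline\sigma_{2n+1}\oplus\Ss$. Let $J$ be the ideal generated by $\Ss$, and let $R$ be the kernel of the natural surjection onto $\fe$.

\begin{cor}\label{corA}
One has $R\cap[J,J]=[J,R\cap J]$. Thus, if every term of a relation between zeta and exceptional elements contains at least two exceptional elements, then the relation follows from relations of lower weight and depth.
\end{cor}

The number of zeta elements in each term is arbitrary.

\subsubsection{A lower bound in every depth}
Our second theorem limits the relations between the zeta elements themselves. Define rational numbers $b_r$ by $b_0=1$ and
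\begin{equation}\label{br}
(2^r-1)\,b_r=\sum_{j=1}^{\min(r,4)}\frac{2^{r-j}}{j}\,b_{r-j}\qquad(r\ge1).
\end{equation}

\begin{thm}\label{thmB}
For every $r\ge1$, as $m\to\infty$,
\[
d_{2m+r,r}\ \ge\ \dim(\U\godd)_{2m+r,r}\ \ge\ \big(b_r-o(1)\big)\frac{m^{r-1}}{(r-1)!}.
\]
Moreover $b_r\ge0.7679^{\,r}$ for all $r$.
\end{thm}

The proportion of the predicted dimension \eqref{cr} which this provides is as follows.
\[
\begin{array}{c|ccccc}
r&\le4&5&6&7&8\\ \hline
b_r/c_r&1&0.984\ldots&0.964\ldots&0.941\ldots&0.918\ldots
\end{array}
\]

The proof also rests on a free ideal. For a finite abelian group $G$ there is an analogue $\g(G)$ of $\godd$, in which even polynomials are replaced by even functions on $G$ (\S\ref{sectindex}).

\begin{thm}\label{thmC}
If $H\subset G$ has index two, then $\g(G)$ is the semi-direct product of $\g(H)$ and a graded ideal which is a free Lie algebra.
\end{thm}

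After rescaling, the Poincar\'e series of $\U\g(\Z/n)$ converge as $n\to\infty$. Theorem \ref{thmC} compares the limit with itself at twice the scale, and so turns information in depth at most four into a bound in every depth. Reduction modulo a large prime then carries the bound over to polynomials.

\subsubsection{Discussion}
These results do not prove the conjecture. Corollary \ref{corA} does not exclude a new relation which has a term of degree zero or one in the exceptional elements. Theorem \ref{thmB} is asymptotic in the weight, and beyond depth four it loses about $2.6\%$ of the predicted dimension with each further unit of depth. We prove nothing about the equalities $\fe=\gd=\ls$.

\subsection{Contents of the paper}
Section \ref{sectrem} recalls the Ihara bracket in a form which covers both polynomials and functions on finite groups. In \S\ref{sectsparse} we determine the sparse elements of a Lie algebra generated in depth one. In \S\ref{sectexc} we show that this Lie algebra contains the $\e_f$, and deduce Theorem \ref{thmA}. Theorem \ref{thmC} is proved in \S\ref{sectindex}. Section \ref{sectrank} compares finite groups with polynomials, and \S\ref{sectenum} completes the proof of Theorem \ref{thmB}.

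\subsubsection{Related work}
The dimensions \eqref{BK} are known in depths two and three by work of Zagier and Goncharov \cite{G1,G2,IKZ}. Goncharov studied depth four in \cite{G3}, and his theorem at prime level is the input in low depth for Theorem \ref{thmB}. Upper bounds for totally odd values in low depth are obtained in \cite{T,DMNW}. Naef and Willwacher \cite{NW} verified the predicted dimensions up to weight $29$. We have not found in the literature a lower bound of order $m^{r-1}$ for arbitrary $r$.

The conjecture is related to Koszulity in \cite{EL}, and to distributivity of lattices in \cite{CGS}. Other families of elements of depth four are due to Ecalle (see \cite{BKS}) and to Brown \cite{Br2}. The recent proof of the Deligne--Drinfeld conjecture, for which see \cite{W}, determines dimensions in each weight but not in each depth.

The model for both of our free ideals is the kernel of forgetting a strand in a braid Lie algebra \cite{Dr,I}, or more generally in the Lie algebra of a fibre-type arrangement \cite{FR}. The injectivity of $\pi$ is reminiscent of the theorem that multiple zeta values are spanned by those with no entry equal to $1$ \cite{HMSW}. The approximation argument of \S\ref{sectrank} is L\"uck's \cite{L}, in the generality of \cite{ES}. That symmetric powers of a representation of a finite group are asymptotically free is also known \cite{Bry}. We include proofs of the forms we need.

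\section{Reminders on the Ihara bracket}\label{sectrem}

\subsection{Notation}
Let $Y$ be an abelian group and $\Or$ an algebra of $\Q$-valued functions on $Y$. Two cases will occur: $Y=\Q$ with $\Or=\Q[y]$, and $Y$ finite with $\Or=\Q^Y$.

We regard $\Or^{\otimes r}$ as a space of functions of $r$ variables. The product in the tensor algebra $T=T(\Or)$ is then
\[
(vw)(y_1,\ldots,y_{r+s})=v(y_1,\ldots,y_r)\,w(y_{r+1},\ldots,y_{r+s}).
\]
We write $1$ for the unit of $T$, and $\one\in\Or$ for the constant function. The pointwise product in $\Or$ is written $h\cdot h'$.

The free Lie algebra $\LL(\Or)=\bigoplus_r\LL_r(\Or)$ lies in $T$, and $\LL_2(\Or)$ consists of the antisymmetric functions. We shall use the Shirshov--Witt theorem: every Lie subalgebra of a free Lie algebra over a field is free \cite[Theorem 2.5]{Re}. A graded subalgebra is free on homogeneous generators.

\subsection{Cyclically invariant functions}
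For $r\ge1$ let $\fa_r\subset\Or^{\otimes(r+1)}$ be the space of cyclically invariant functions $a(y_0,\ldots,y_r)$, and let $\fa=\bigoplus_r\fa_r$. For $x\in Y$ put $a_x=a(x,-)\in\Or^{\otimes r}$. Let $D_a$ be the derivation of $T$ given on $h\in\Or$ by
\begin{equation}\label{Da}
(D_ah)(y_0,\ldots,y_r)=\big(h(y_0)-h(y_r)\big)\,a(y_0,\ldots,y_r).
\end{equation}
Note that $D_a\one=0$. For $w\in T$ and $b\in\fa_s$ define
\begin{align}
a\circ w&=a_0w+D_aw,\label{circ}\\
\{a,b\}&=\cyc a(y_0,\ldots,y_r)\big(b(y_0,y_{r+1},\ldots,y_{r+s})-b(y_r,y_{r+1},\ldots,y_{r+s})\big).\label{bracket}
\end{align}

\begin{lem}\label{lemlie}
For all $x\in Y$,
\begin{equation}\label{tder}
\{a,b\}_x=[a_x,b_x]+D_ab_x-D_ba_x .
\end{equation}
The bracket \eqref{bracket} makes $\fa$ a graded Lie algebra, which acts on $T$ both by $D$ and by $\circ$. For $\Or=\Q[y]$ it restricts to the Ihara bracket on $\ls$.
\end{lem}

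\begin{proof}
Let $n=r+s$. Write the summand of \eqref{bracket}, with all indices shifted by $i\in\Z/(n+1)$, as $P_i-Q_i$. With $x=y_0$, cyclic invariance gives $a_xb_x=P_0$ and $b_xa_x=Q_{s+1}$, as well as
\[
D_ab_x=\sum_{i=1}^s(P_i-Q_i),\qquad D_ba_x=\sum_{j=1}^r(Q_{s+j+1}-P_{s+j}).
\]
This proves \eqref{tder}.

An identity between functions can be tested on finite subsets of $Y$, and the formulae commute with restriction to subsets. On a finite set let $t_x$ be the characteristic function of $x$. Then \eqref{Da} reads
\begin{equation}\label{special}
D_at_x=[t_x,a_x].
\end{equation}
Together with \eqref{tder} and the Jacobi identity, this gives $[D_a,D_b]=D_{\{a,b\}}$. Hence, for each $x$, the assignment $a\mapsto(w\mapsto a_xw+D_aw)$ takes \eqref{bracket} to the commutator. These assignments are jointly injective, as one sees by taking $w=1$. So \eqref{bracket} is a Lie bracket.

Finally, for $a,b\in\ls$ the polynomial formula for the Ihara action in \cite[\S6]{Br} becomes $a_{y_0}b_{y_0}+D_ab_{y_0}$, by the dihedral symmetry of $a$. Its antisymmetrization is \eqref{tder}.
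\end{proof}

The space $\fa_1$ consists of the symmetric functions of two variables. For $a\in\fa_1$ and $h\in\Or$ the function $D_ah$ is antisymmetric, so $D_a$ preserves $\LL(\Or)$.

\section{Sparse elements}\label{sectsparse}

In this section and the next, $\Or=\Q[y]$ and $\Or_+=y\Q[y]$. We identify $z_n$ with $y^n\in\Or_+$. Let $\ft\subset\fa$ be the Lie algebra generated by $\fa_1$. It contains the zeta elements, but its elements need not be translation invariant.

\subsection{Cyclic sums}
For $U\in\Or^{\otimes r}$ with $r\geq1$, define a sparse polynomial in $y_0,\ldots,y_r$ by
\[
\mu(U)=\cyc U(y_1,\ldots,y_r)\ \in\ \fa_r .
\]
For $h\in\Or$ let $E_h$ be the derivation of $T$ with $E_h(h')=[h\cdot h',\one]$ for $h'\in\Or$.

\begin{lem}\label{lemmu}
For $a\in\fa$ and $h\in\Or$,
\begin{align}
\{a,\mu(U)\}&=\mu(D_aU),\label{mu1}\\
\{\mu(h),\mu(U)\}&=-\mu([h,U])+\mu(E_hU).\label{mu2}
\end{align}
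\end{lem}

\begin{proof}
The summand of \eqref{bracket} is obtained by applying $D_a$ to the first tensor factor of $b$. Now $\mu(U)$ is the sum of all rotations of the tensor $\one U$. So $\{a,\mu(U)\}$ is the cyclic sum of $D_a(\one U)=\one D_aU$, which is \eqref{mu1}. Next,
\[
D_{\mu(h)}h'=\big(h'(y_0)-h'(y_1)\big)\big(h(y_0)+h(y_1)\big)=-[h,h']+[h\cdot h',\one].
\]
Hence
\begin{equation}\label{Dmu}
D_{\mu(h)}=-\operatorname{ad}(h)+E_h,
\end{equation}
and \eqref{mu2} follows from \eqref{mu1}.
\end{proof}

\subsection{A free ideal}
\begin{defn}
Let $\lambda:\LL(\Or)\to\ft$ be the Lie algebra homomorphism such that $\lambda(h)=-\mu(h)=-h(y_0)-h(y_1)$ for $h\in\Or$.
\end{defn}

The cyclic sum $\mu([h\cdot h',\one])$ vanishes. So \eqref{mu2} gives
\begin{equation}\label{lam2}
\lambda(U)=-\mu(U)\qquad\text{for }U\in\LL_1(\Or)\oplus\LL_2(\Or).
\end{equation}

\begin{prop}\label{propsparse}
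The image of $\lambda$ is an ideal of $\ft$, and it consists exactly of the sparse elements of $\ft$. It equals $\Q\lambda(\one)\oplus\lambda(\LL(\Or_+))$, and $-\pi\lambda$ is the identity on $\LL(\Or_+)$.
\end{prop}

\begin{proof}
Let $a\in\fa_1$. We claim that $\{a,\lambda(U)\}=\lambda(D_aU)$ for all $U\in\LL(\Or)$. For $U\in\Or$ this follows from \eqref{mu1} and \eqref{lam2}. Both sides obey the Leibniz rule in $U$, so it holds in general. Therefore the image of $\lambda$ is an ideal of $\ft$. Taking $U=\one$ shows that the constant polynomial $\lambda(\one)$ is central in $\ft$, which gives the stated decomposition of the image.

By \eqref{mu1} the image of $\mu$ is an ideal of $\fa$. It thus contains the image of $\lambda$, whose elements are therefore sparse. For the converse, let $\ft_+$ be the Lie algebra generated by $y_0y_1\fa_1$. By \eqref{bracket}, each of its elements of depth $r$ is divisible by $y_0\cdots y_r$, so it contains no non-zero sparse element. Since $\fa_1=\mu(\Or)+y_0y_1\fa_1$, we have $\ft=\operatorname{im}\lambda+\ft_+$. Hence every sparse element of $\ft$ lies in $\operatorname{im}\lambda$.

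Every $D_a$ kills $\one$, so the action \eqref{circ} descends to the quotient $T/(\one)=T(\Or_+)$. By definition, $\pi(a)$ is the class of $a\circ1=a_0$ in this quotient. For $h\in\Or_+$ we have $\lambda(h)_0=-h$, and \eqref{Dmu} gives
\[
\lambda(h)\circ w\equiv-hw+[h,w]=-wh\pmod{(\one)} .
\]
The map $U\mapsto(w\mapsto-wU)$ is a homomorphism of Lie algebras. Hence $\lambda(U)\circ w\equiv-wU$ for all $U\in\LL(\Or_+)$. Taking $w=1$ yields $\pi\lambda(U)=-U$.
\end{proof}

\section{Exceptional elements as brackets of elements of depth one}\label{sectexc}

\subsection{A Lie polynomial attached to a period polynomial}
Fix $f\in\Ss$ and write $f_1=\sum c_{ab}X^aY^b$. The exponents $a,b$ are odd, and $c_{ab}=-c_{ba}$. Put
\[
\xi=y\in\Or,\qquad\phi_a=(y_2-y_1)^a\in\LL_2(\Or),\qquad F=f_0(y_1-y_2,\,y_3-y_2),
\]
and abbreviate $F_{ijk}=F(y_i,y_j,y_k)$. The polynomial $f_0$ is symmetric and divisible by $XY$. Dividing the three-term relation for $f$ by $XY(X-Y)$ gives
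\[
f_0(X,Y)+f_0(Y-X,-X)+f_0(-Y,X-Y)=0 .
\]
In terms of $F$ these properties become
\begin{equation}\label{Fprop}
F_{ijk}=F_{kji},\qquad F(y,y,z)=0,\qquad F_{ijk}+F_{jki}+F_{kij}=0 .
\end{equation}

It follows that $F\in\LL_3(\Or)$. Indeed, write $F_{123}-F_{132}$ as a sum of terms $h(y_1)\phi(y_2,y_3)$ with $\phi$ antisymmetric. The sum of the corresponding brackets $[h,\phi]$ is $F_{123}-F_{132}-F_{312}+F_{321}=3F$.

\begin{thm}\label{thmformula}
The exceptional element $\e_f$ lies in $\ft$. More precisely,
\[
\e_f=\lambda\Big(\tfrac12\sum_{a,b}c_{ab}\,[\phi_a,\phi_b]+[\xi,F]\Big).
\]
\end{thm}

\begin{proof}
We first show that $\lambda(F)=-\mu(F)$. Let $U=[h,\phi]$ with $h\in\Or$ and $\phi\in\LL_2(\Or)$. By \eqref{lam2} and \eqref{mu2} we have $\lambda(U)=-\mu(U)+\mu(E_h\phi)$, where
\[
E_h\phi=\big(h(y_1)-h(y_3)\big)\phi(y_1,y_3)+h(y_2)\phi(y_1,y_2)-h(y_2)\phi(y_2,y_3).
\]
Set $s_U(y,z)=U(y,y,z)+U(z,z,y)$, which equals $(h(y)-h(z))\phi(y,z)$. Then
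\[
\lambda(U)=-\mu(U)+\cyc\big(s_U(y_1,y_3)-s_U(y_1,y_2)\big).
\]
This formula is linear in $U$, so it holds on all of $\LL_3(\Or)$. By \eqref{Fprop} we have $s_F=0$, and hence $\lambda(F)=-\mu(F)$. The theorem is therefore equivalent to
\begin{equation}\label{goal}
\e_f=\{\mu(\xi),\mu(F)\}+\tfrac12\sum_{a,b}c_{ab}\{\mu(\phi_a),\mu(\phi_b)\}.
\end{equation}

Consider the first term. From the definition of $E_\xi$,
\[
E_\xi F=y_3F_{123}-y_2F_{234}+(y_1-y_3)F_{134}+(y_2-y_4)F_{124},
\]
while $[\xi,F]=y_1F_{234}-y_4F_{123}$. We apply \eqref{mu2} and rotate the indices in each term:
\begin{multline}\label{first}
\{\mu(\xi),\mu(F)\}=\cyc\Big((y_0-y_1)F_{234}+(y_3-y_1)F_{123}\\
+(y_0-y_2)F_{023}+(y_3-y_0)F_{230}\Big).
\end{multline}

For the second term, write $(ij|kl)=f_1(y_j-y_i,\,y_l-y_k)$. This symbol changes sign when either pair is reversed, and when the two pairs are exchanged. Since $f_1=(X-Y)f_0$,
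\begin{equation}\label{overlap}
(ji|jk)=(y_i-y_k)F_{ijk}.
\end{equation}
Extend the symbol bilinearly to formal sums of pairs. Then \eqref{bracket} gives
\[
\sum_{a,b}c_{ab}\{\mu(\phi_a),\mu(\phi_b)\}=\cyc\big(01+12+20\,\big|\,03+40-23-42\big).
\]
Write $\sim$ for equality up to a rotation of the indices. Among the twelve terms, $-(01|42)$ and $(12|03)$ cancel in the cyclic sum. The other ten form five pairs:
\begin{align*}
-(01|23)&\sim(12|40),\\
-(12|23)&\sim(01|40)\sim(21|23),\\
-(20|23)&\sim(01|03)\sim(23|20),\\
-(12|42)&\sim(20|40)\sim-(32|30),\\
-(20|42)&\sim(20|03)=-(02|03).
\end{align*}
Using $-(01|23)\sim(34|12)$ and \eqref{overlap}, we obtain
\begin{multline}\label{second}
\tfrac12\sum_{a,b}c_{ab}\{\mu(\phi_a),\mu(\phi_b)\}=\cyc\Big((34|12)+(y_1-y_3)F_{123}\\
+(y_3-y_0)F_{023}+(y_0-y_2)F_{230}+(y_3-y_2)F_{302}\Big).
\end{multline}

Add \eqref{first} and \eqref{second}. The terms in $F_{123}$ cancel. The terms in the variables $y_0,y_2,y_3$ add up to $(y_3-y_2)(F_{023}+F_{230}+F_{302})$, which vanishes by \eqref{Fprop}. What remains is the cyclic sum of $(34|12)+(y_0-y_1)F_{234}$. This is \eqref{ef}, and \eqref{goal} is proved.
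\end{proof}

\subsection{Proofs of Theorem \ref{thmA} and Corollary \ref{corA}}
By Theorem \ref{thmformula} and Lemma \ref{lemlie}, $\fe$ is a Lie subalgebra of $\ft$. By Proposition \ref{propsparse}, $\fs=\fe\cap\operatorname{im}\lambda$. This is an ideal of $\fe$, and it contains every $\e_f$. No element of $\fe$ has a constant term, so $\fs\subset\lambda(\LL(\Or_+))$.

On $\lambda(\LL(\Or_+))$ the map $-\pi$ is inverse to $\lambda$. It is therefore an injective Lie algebra homomorphism into $\LL(\Or_+)$. By the Shirshov--Witt theorem, every Lie subalgebra of $\fs$ is free. This proves Theorem \ref{thmA}.

The ideal of $\fe$ generated by the exceptional elements is $J/(R\cap J)$. It is free, so its second homology vanishes. In the exact sequence
\[
H_2\big(J/(R\cap J)\big)\longrightarrow(R\cap J)/[J,R\cap J]\longrightarrow J/[J,J]
\]
the second map is thus injective. This is Corollary \ref{corA}.\qed

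\section{Subgroups of index two}\label{sectindex}

\subsection{The Lie algebra of a finite abelian group}
Let $Y=G$ be a finite abelian group and $\Or=\Q^G$. Let $V(G)$ be the space of even functions on $G$ which vanish at $0$. For $f\in V(G)$ put $k_f=f(y_1-y_0)\in\fa_1$.

\begin{defn}
Let $\g(G)\subset\fa$ be the graded Lie algebra generated by the $k_f$ for $f\in V(G)$.
\end{defn}

\begin{lem}\label{lemPBW}
The map $\U\g(G)\to T$ given by $u\mapsto u\circ1$ is injective. So is the map $a\mapsto D_a$ on $\g(G)$.
\end{lem}

\begin{proof}
By \eqref{tder}, \eqref{special} and induction on the degree, every $a\in\g(G)$ has $a_x\in\LL(\Or)$ for all $x$. So $D_a$ preserves $\LL(\Or)$, and also the Poincar\'e--Birkhoff--Witt filtration of $T=\U\LL(\Or)$. Hence $u\mapsto u\circ1$ is filtered. Its associated graded is the map of symmetric algebras induced by $a\mapsto a_0$. This map is injective, because the elements of $\g(G)$ are translation invariant.

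If $D_a=0$, then the Lie element $a_0$ commutes with $t_0$, so it is a multiple of $t_0$. Since the functions in $V(G)$ vanish at $0$, this forces $a=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $X=G\setminus H$. We extend functions on $H$ or $X$ by zero. Let $\g'\subset\g(G)$ be generated by the $k_f$ with $f\in V(H)$. Its elements are translation invariant, and by \eqref{bracket} they are supported on tuples which lie in a single coset of $H$. So restriction to $H$ is an isomorphism $\g'\cong\g(H)$.

For an \emph{arbitrary} function $h\in\Q^X$ define $\kappa(h)\in\fa_1$ by
\[
\kappa(h)(y_0,y_1)=\begin{cases}h(y_1-y_0)&\text{if }y_0\in H,\ y_1\in X,\\ h(y_0-y_1)&\text{if }y_0\in X,\ y_1\in H,\\0&\text{otherwise.}\end{cases}
\]
If $h$ is even then $\kappa(h)=k_h$. Extend $\kappa$ to a Lie algebra homomorphism $\LL(\Q^X)\to\fa$.

Let $f\in V(H)$. The derivation $D_{k_f}$ preserves $\LL(\Q^X)$, and we claim that
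\begin{equation}\label{kappa}
\{k_f,\kappa(U)\}=\kappa(D_{k_f}U)\qquad\text{for all }U\in\LL(\Q^X).
\end{equation}
By the Leibniz rule it suffices to treat $U=h\in\Q^X$. Both sides vanish on triples in a single coset. By cyclic invariance it remains to evaluate them at a triple $(x,y,z)$ in which $y$ and $z$ lie in one coset and $x$ in the other. Put $\epsilon=1$ if $x\in H$ and $\epsilon=-1$ otherwise. Put $y'=\epsilon(y-x)$ and $z'=\epsilon(z-x)$, which lie in $X$. Formula \eqref{bracket} gives
\begin{align*}
\{\kappa(h),\kappa(h')\}(x,y,z)&=h(y')h'(z')-h(z')h'(y'),\\
\{k_f,\kappa(h)\}(x,y,z)&=f(z-y)\big(h(y')-h(z')\big).
\end{align*}
The first line says that $\kappa(U)(x,y,z)=U(y',z')$ for all $U\in\LL_2(\Q^X)$. Since $f$ is even, the second line equals $(D_{k_f}h)(y',z')$. This proves \eqref{kappa}.

The function $\kappa(h)$ vanishes on $X^2$, and $\kappa(h)_0=h$. Writing $w|_X$ for the restriction of all variables to $X$, we therefore have $(\kappa(h)\circ w)|_X=h\,(w|_X)$. It follows that $(\kappa(U)\circ w)|_X=U\,(w|_X)$ for all $U\in\LL(\Q^X)$. Taking $w=1$ gives
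\[
\kappa(U)_0|_X=U .
\]
On the other hand, $a_0|_X=0$ for $a\in\g'$. So $\kappa$ is injective, and its image meets $\g'$ trivially.

By \eqref{kappa}, the sum $\operatorname{im}\kappa\oplus\g'$ is a Lie algebra in which $\operatorname{im}\kappa$ is an ideal. It contains all generators of $\g(G)$, and $\g(G)$ contains $\g'$. Hence $\g(G)=\fn\rtimes\g'$, where $\fn=\g(G)\cap\operatorname{im}\kappa$. The ideal $\fn$ is isomorphic to a graded subalgebra of $\LL(\Q^X)$, so it is free.\qed

\section{From finite groups to polynomials}\label{sectrank}

\subsection{Approximation of ranks}
Let $\Gamma$ be a group. Call a sequence of finite $\Gamma$-sets $Z_n$ \emph{asymptotically free} if, for each $g\ne1$, the proportion of points of $Z_n$ fixed by $g$ tends to zero. A matrix $A$ over $\Z[\Gamma]$ and a finite $\Gamma$-set $Z$ determine an integer matrix $A_Z$, through the permutation representation on $Z$.

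\begin{lem}\label{lemluck}
\textup{(i)} For every asymptotically free sequence $Z_n$, the ratio $\rk_\Q(A_{Z_n})/|Z_n|$ converges to the von Neumann rank $\rk^{(2)}(A)$. In particular the limit does not depend on the sequence.

\textup{(ii)} There is a constant $C$, depending only on $A$, such that for all $Z$ and all primes $p$,
\[
\rk_{\F_p}(A_Z)\ge\rk_\Q(A_Z)-C|Z|/\log p .
\]
\end{lem}

\begin{proof}
Let $A$ have $k$ columns. Let $M\ge2$ bound the sum of the absolute values of all its coefficients, so that $A_Z$ has operator norm at most $M$.

(i) Let $\nu_n$ be the counting measure of the eigenvalues of $A_{Z_n}^tA_{Z_n}$, divided by $|Z_n|$. It is supported on $[0,M^2]$. Asymptotic freeness implies that its moments converge to those of the spectral measure $\nu$ of $A^*A$ on $\ell^2(\Gamma)^k$. So $\nu_n\to\nu$ weakly. The product of the non-zero eigenvalues is a positive integer, whence
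\[
\nu_n\big((0,\varepsilon)\big)\le\frac{2k\log M}{\log(1/\varepsilon)}\qquad(0<\varepsilon<1).
\]
It follows that $\nu_n(\{0\})\to\nu(\{0\})$. By definition, $\rk^{(2)}(A)=k-\nu(\{0\})$.

(ii) Let $\rho=\rk_\Q(A_Z)$ and choose a non-zero minor of size $\rho$. Its absolute value is at most $M^{k|Z|}$. If the rank modulo $p$ is $\rho-\delta$, then this minor is divisible by $p^\delta$. So we may take $C=k\log M$.
\end{proof}

\subsection{The Ihara action as an element of a group ring}
Fix $r\geq1$ and let $\Gamma=\GL_r(\Z)$. It acts on $Y^r$, and so on $\Or^{\otimes r}$. For an even function $f$, with $k_f=f(y_1-y_0)$, and for $w\in\Or^{\otimes(r-1)}$, formula \eqref{circ} reads
\begin{multline*}
(k_f\circ w)(y_1,\ldots,y_r)=f(y_1)\,w(y_2,\ldots,y_r)\\
+\sum_{i=1}^{r-1}f(y_{i+1}-y_i)\big(w(\ldots,\widehat{y_{i+1}},\ldots)-w(\ldots,\widehat{y_i},\ldots)\big).
\end{multline*}
Each term is, up to sign, the transform of $f\otimes w$ by an element of $\Gamma$. By induction there is an element $C_r\in\Z[\Gamma]$, independent of $Y$, such that
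\[
k_{f_1}\circ\big(\cdots\circ(k_{f_r}\circ1)\big)=C_r(f_1\otimes\cdots\otimes f_r)
\]
for all even functions $f_1,\ldots,f_r$. Put
\[
A_r=C_r\sum_{\epsilon}\epsilon,\qquad\gamma_r=2^r\rk^{(2)}(A_r),\qquad\gamma_0=1,
\]
where $\epsilon$ runs over the diagonal matrices with entries $\pm1$.

\begin{prop}\label{propfinite}
As $n\to\infty$, one has $\dim\U\g(\Z/n)_r=\big(\gamma_r+o(1)\big)(n/2)^r$.
\end{prop}

\begin{proof}
By Lemma \ref{lemPBW}, the left side is the rank of $C_r$ on $V(\Z/n)^{\otimes r}$. This space has codimension $O(n^{r-1})$ in the space of functions which are even in each variable. So the left side is the rank of $A_r$ on all functions on $(\Z/n)^r$, up to $O(n^{r-1})$. An element $g\ne1$ of $\Gamma$ fixes $O(n^{r-1})$ points of $(\Z/n)^r$. Now apply Lemma \ref{lemluck}(i).
\end{proof}

\begin{prop}\label{proppoly}
As $m\to\infty$, one has
\[
\dim(\U\godd)_{2m+r,r}\ge\big(\gamma_r-o(1)\big)\frac{m^{r-1}}{(r-1)!}.
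\]
\end{prop}

\begin{proof}
The case $r=1$ is clear, so let $r\ge2$. Let $P_{2m}$ be the lattice of homogeneous polynomials of degree $2m$ in $\Z[y_1,\ldots,y_r]$. The algebra $\U\godd$ acts on $T$ by $\circ$. So the left side is at least the rank of $C_r$ on the span of the monomials of degree $2m$ with positive even exponents. Allowing zero exponents changes this rank by $O(m^{r-2})$. Since $\dim(P_{2m}\otimes\Q)\sim2^{r-1}m^{r-1}/(r-1)!$, it suffices to prove
\begin{equation}\label{toprove}
\liminf_{m\to\infty}\frac{\rk(A_r\mid P_{2m}\otimes\Q)}{\dim(P_{2m}\otimes\Q)}\ \ge\ 2\rk^{(2)}(A_r).
\end{equation}

Choose a prime $p\equiv-1\pmod{2r}$, and let $\Gamma_p$ be the image of $\Gamma$ in $\GL_r(\F_p)$. A scalar in $\Gamma_p$ has order dividing $\gcd(2r,p-1)=2$. So $\Delta=\Gamma_p/\{\pm1\}$ acts faithfully on the function field $K$ of $\mathbb P^{r-1}$ over $\F_p$. It also acts on the graded ring $B=\bigoplus_mB_m$, where $B_m=P_{2m}\otimes\F_p$.

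We claim that $B_m$ contains a free $\F_p[\Delta]$-module $W_m$ of dimension $(1-o(1))\dim B_m$. Let $B'$ be obtained from $B$ by inverting the non-zero homogeneous invariants. By taking norms, one sees that every non-zero homogeneous element becomes invertible. By Hilbert's Theorem 90, $B'_1$ contains a non-zero invariant $z$, and then $B'=K[z^{\pm1}]$. The normal basis theorem gives an element $\theta\in K$ whose conjugates form a basis of $B'$ over $(B')^\Delta$. After multiplying $\theta$ by a homogeneous invariant, we may assume that $\theta\in B$. Put
\[
W=\bigoplus_{g\in\Delta}B^\Delta\,g\theta\ \subset\ B .
\]
Each graded piece $W_m$ is a free $\F_p[\Delta]$-module. As $B$ is a finite $B^\Delta$-module, there is a non-zero invariant $\delta\in B_e$, for some $e$, with $\delta B\subset W$. So $\dim W_m\ge\dim B_{m-e}$, which proves the claim.

Ranks cannot increase under reduction modulo $p$ or restriction to a submodule. So the left side of \eqref{toprove} is at least
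\[
\frac{\rk(A_r\mid\F_p[\Delta])}{|\Delta|}=2\,\frac{\rk(A_r\mid\F_p[\Gamma_p])}{|\Gamma_p|}.
\]
The equality holds because $A_r$ kills the summand of $\F_p[\Gamma_p]$ on which the matrix $-1$ acts by $-1$. The $\Gamma$-sets $\Gamma_p$ are asymptotically free as $p\to\infty$. By the two parts of Lemma \ref{lemluck}, the last expression tends to $2\rk^{(2)}(A_r)$.
\end{proof}

\section{Enumeration of dimensions}\label{sectenum}

\subsection{A positivity property}
Put $\GG(u)=\sum_{r\geq0}\gamma_ru^r$, and define
\[
\omega(u)=\sum_{j\ge1}\omega_ju^j=1-\frac{\GG(u)}{\GG(2u)} .
\]

\begin{prop}\label{proppos}
All the coefficients $\omega_j$ are non-negative.
\end{prop}

\begin{proof}
Let $\mathcal X_n(t)$ be the Poincar\'e series of $\U\g(\Z/n)$. Apply Theorem \ref{thmC} to $G=\Z/2n$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal X_{2n}/\mathcal X_n$ is the Poincar\'e series of the free associative algebra $\U\fn$. So $1-\mathcal X_n/\mathcal X_{2n}$ counts the free generators of $\fn$, and has non-negative coefficients. Substitute $t=2u/n$ and let $n\to\infty$. By Proposition \ref{propfinite}, $\mathcal X_n(t)\to\GG(u)$ and $\mathcal X_{2n}(t)\to\GG(2u)$ coefficientwise.
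\end{proof}

\subsection{Depth at most four}
Let $p$ be an odd prime and $\zeta$ a primitive $p$-th root of unity. Let $\fc$ be the graded Lie algebra dual to Goncharov's extended diagonal cyclotomic Lie coalgebra of level $p$ \cite[\S1.1]{G3}. It is the product of a one-dimensional Lie algebra in degree one and a Lie algebra $\fc'$. The latter is the part, with weight equal to depth, of the depth-graded motivic Lie algebra of the fundamental group of $\mathbb G_m-\mu_p$.

The Lie algebra $\fc'$ consists of derivations of the free Lie algebra on generators $t_x$, $x\in\Z/p$. Its part of degree one is dual to $\Z[\zeta,1/p]^\times\otimes\Q$. Up to sign, a linear form $\varphi$ acts by $D_{k_f}$, where $f(x)=\varphi(1-\zeta^x)$ for $x\ne0$; see \cite[\S5]{DG}. The elements $1-\zeta^x$ with $1\le x\le(p-1)/2$ form a basis, so every $f\in V(\Z/p)$ occurs. By Lemma \ref{lemPBW}, the subalgebra of $\fc'$ generated in degree one is $\g(\Z/p)$.

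Let $\Gamma_1(k;p)\subset\GL_k(\Z)$ be the stabilizer of $(0,\ldots,0,1)$ modulo $p$, and let $H^i_{(k)}(\fc)$ be the part of degree $k$ of the cohomology of $\fc$.

\begin{thm}[Goncharov {\cite[Theorem 1.2]{G3}}]\label{thmG}
There are isomorphisms
\begin{align*}
H^i_{(2)}(\fc)&\cong H^{i-1}(\Gamma_1(2;p),\det)&&(i=1,2),\\
H^i_{(3)}(\fc)&\cong H^{i}(\Gamma_1(3;p),\Q)&&(i=1,2,3),\\
H^i_{(4)}(\fc)&\cong H^{i+2}(\Gamma_1(4;p),\det)&&(i=2,3,4),
\end{align*}
and $H^1_{(4)}(\fc)$ is a quotient of $H^3(\Gamma_1(4;p),\det)$.
\end{thm}

\begin{cor}\label{corlow}
One has $\gamma_r=c_r$ for $r\le4$.
\end{cor}

\begin{proof}
For $k\ge3$ all $\ell^2$-Betti numbers of $\GL_k(\Z)$ vanish \cite{Bo}. The coset spaces of the subgroups $\Gamma_1(k;p)\cap\mathrm{SL}_k(\Z)$ are $(\F_p^k\setminus0)\times\{\pm1\}$, and these are asymptotically free as $p\to\infty$. Apply Lemma \ref{lemluck}(i) to the differentials of a resolution of $\Z$ by finitely generated free $\Z[\GL_k(\Z)]$-modules. It shows that the Betti numbers of these subgroups are $o(p^k)$. Hence $\dim H^i_{(k)}(\fc)=o(p^k)$ for $k=3,4$ and all $i$.

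In degree two, $H^1_{(2)}(\fc)=0$, and the genus formula for $X_1(p)$ gives $\dim H^2_{(2)}(\fc)=p^2/24+O(p)$. In degree one, $\dim\fc_1=(p+1)/2$.

The Poincar\'e series of $\U\fc$ is the inverse of $\sum_{i,k}(-1)^i\dim H^i_{(k)}(\fc)\,t^k$. For $t=2u/p$ this sum tends to $1-u+u^2/6$ modulo $u^5$. Therefore
\[
\dim(\U\fc)_r=\big(c_r+o(1)\big)(p/2)^r\qquad(r\le4).
\]
Up to degree four, $\U\fc$ is generated by $V(\Z/p)$ and by $o(p^k)$ further elements in each degree $k$, by the estimates for $H^1$. So $\U\g(\Z/p)_r$ has codimension $o(p^r)$ in $(\U\fc)_r$ for $r\le 4$. Now compare with Proposition \ref{propfinite}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
By Corollary \ref{corlow},
\[
\omega(u)\equiv\frac{u-u^2/2}{1-u+u^2/6}\equiv u+\frac{u^2}2+\frac{u^3}3+\frac{u^4}4\pmod{u^5}.
\]
Take the coefficient of $u^r$ in $\GG(2u)-\GG(u)=\omega(u)\GG(2u)$. By Proposition \ref{proppos},
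\[
(2^r-1)\gamma_r=\sum_{j=1}^r\omega_j\,2^{r-j}\gamma_{r-j}\ \ge\ \sum_{j=1}^{\min(r,4)}\frac{2^{r-j}}j\,\gamma_{r-j}.
\]
Comparing with \eqref{br}, we get $\gamma_r\ge b_r$ by induction. The inequalities of the theorem now follow from Proposition \ref{proppoly} and the inclusion $\U\godd\subset\U\gd$.

Finally, let $q=0.7679$. The numbers $b_0,\ldots,b_3$ are $1,1,\frac56,\frac23$, so $b_r\ge q^r$ for $r\le3$. One has $\sum_{j=1}^4(2q)^{-j}/j=1.00006\ldots>1$. For $r\ge4$, induction and \eqref{br} therefore give
\[
b_r\ \ge\ \sum_{j=1}^4\frac{b_{r-j}}{2^jj}\ \ge\ q^r\sum_{j=1}^4\frac{(2q)^{-j}}{j}\ \ge\ q^r .
\]
This completes the proof.\qed

\begin{rem}
Theorem \ref{thmG} enters only through $\omega_2,\omega_3,\omega_4$, and is not used for Theorems \ref{thmA} and \ref{thmC}. Its cases of degree two and three go back to \cite{G1,G2}. On their own they give the same statement with the sum in \eqref{br} stopped at $j=3$, and with $0.743$ in place of $0.7679$.
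\end{rem}

\end{document}
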